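\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,upgreek}
\usepackage[margin=.85in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\m}{\mathrm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\K}{\mathscr{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\p}{\partial}
\newcommand{\pint}{\m{P}_{\m{int}}}
\newcommand{\pext}{\m{P}_{\m{ext}}}
\newcommand{\pf}{\mathfrak{P}}
\newcommand{\hint}{\upeta_{\m{int}}}
\newcommand{\rext}{\rho_{\m{ext}}}
\newcommand{\rint}{\rho_{\m{int}}}
\newcommand{\Oi}{\Omega_{\m{int}}}
\newcommand{\Ot}{\Omega_{\m{tot}}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arccosh}{arccosh}
\DeclareMathOperator{\diag}{diag}

\newtheorem{lem}{Lemma}[section]
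\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{dfn}[lem]{Definition}

\title[Knotted rotating bubbles]{Knotted rotating bubbles of compressible fluid in an incompressible fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the possible isotopy types of a bubble of compressible barotropic fluid that rotates rigidly with a surrounding incompressible fluid, under surface tension and uniform gravity. For bubbles whose pressure exceeds that of the surrounding fluid, the answer is the same for every pressure law. Without rotation, only balls occur. With rotation and no gravity, exactly the unknotted handlebodies occur, in every genus. With both rotation and gravity, every handlebody in $\R^3$ occurs, however it is knotted. This answers a question of Jang and Tice, and it gives exact solutions of the two-phase Euler and Navier--Stokes equations whose free boundary is a torus of any prescribed knot type. The bubbles are built by gluing many small spheres along an equilibrium network of strings.
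\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Jang and Tice \cite{JT} constructed nearly spherical bubbles of compressible fluid that float at rest in an incompressible fluid under weak gravity. They asked whether there are rotating compressible bubbles, and what part gravity plays for them. We answer both questions. It turns out that gravity decides whether a rotating bubble can be knotted.

The fluids fill a connected open set $\Ot\subseteq\R^3$ containing the origin, and the whole system turns rigidly about the $x_3$-axis with angular velocity $\omega$. We work in the rotating frame. By a \emph{body} we mean a smooth, compact, connected, three-dimensional submanifold of $\R^3$ with connected boundary. The compressible fluid occupies an unknown body $\overline{\Oi}\subset\Ot$ with boundary $\Sigma$, and the incompressible fluid occupies $\Omega_{\m{ext}}=\Ot\setminus\overline{\Oi}$. Gravity $-ge_3$ and the centrifugal force together have the potential
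\[
 \psi(x)=\tfrac12\omega^2(x_1^2+x_2^2)-gx_3,
\]
and the equations of equilibrium are
\begin{equation}\label{system}
\begin{cases}
\nabla\pext=\rext\nabla\psi &\text{in }\Omega_{\m{ext}}\\
\nabla[\pint\circ\rint]=\rint\nabla\psi &\text{in }\Oi\\
\sigma\K_\Sigma=\pint\circ\rint-\pext &\text{on }\Sigma.
\end{cases}
\end{equation}
The assumptions on the fluids are those of \cite{JT}. The exterior density $\rext$ and the surface tension $\sigma$ are positive constants. The pressure law $\pint:(0,\infty)\to(0,\infty)$ is smooth, with $\pint'>0$ and $\pint(0^+)=0$. The density $\rint$ is positive on $\overline{\Oi}$. Finally, $\K_\Sigma$ is the sum of the principal curvatures, which equals $2$ on the unit sphere.

A rigid rotation has no strain. Hence every solution of \eqref{system}, set in motion with velocity $\omega e_3\times x$, solves the two-phase free boundary Euler equations, and also the Navier--Stokes equations with arbitrary viscosities.

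As in \cite{JT}, introduce the enthalpy $\hint(z)=\int_{\rext}^z t^{-1}\pint'(t)\,dt$ and the function $\pf=\pint\circ\hint^{-1}$, for which $\pf'=\hint^{-1}$. The first two equations of \eqref{system} say that
\[
 \pext=\pext^\ast+\rext\psi\quad\text{and}\quad \rint=\hint^{-1}(\alpha+\psi)
\]
for constants $\pext^\ast,\alpha\in\R$. The third then reads
\begin{equation}\label{pmc}
 \sigma\K_\Sigma=c+W(\alpha+\psi),
\end{equation}
where
\[
 W(s)=\pf(s)-\pf(0)-\rext s\quad\text{and}\quad c=\pint(\rext)+\rext\alpha-\pext^\ast .
\]
The function $W$ is defined on the range of $\hint$ and satisfies
\begin{equation}\label{Wprop}
 W(0)=W'(0)=0\quad\text{and}\quad W''>0.
\end{equation}
We call $\overline{\Oi}$ a \emph{bubble} if \eqref{system} holds for some $\pext^\ast$ and $\alpha$. We call it \emph{pressurized} if the inner pressure exceeds the outer pressure everywhere on $\Sigma$. Since $W\ge0$, this is automatic when $c>0$, as is the case for the bubbles of \cite{JT}.

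\subsection{Nearly spherical bubbles}

The simplest rotating bubbles come from the implicit function theorem. Fix $\pext^\ast<\pint(\rext)$, put
\begin{equation}\label{R0}
 R_0=\frac{2\sigma}{\pint(\rext)-\pext^\ast},
\end{equation}
and suppose that $\overline{B(0,R_0)}\subset\Ot$. On axisymmetric functions the kernel of $\Delta_{\Sp^2}+2$ is spanned by $x_3$. So for small $(\alpha,g,\omega)$ there are a locally unique axisymmetric $u\in C^{2,1/2}(\Sp^2)$ orthogonal to $x_3$ and a number $\lambda$ such that the radial graph of $R_0+u$ solves
\[
 \sigma\K_\Sigma=c+W(\alpha+\psi)+\lambda\nu_3 .
\]
Here $\nu$ is the outer normal. Multiplying by $\nu_3$ and integrating gives
\[
 \lambda\int_\Sigma\nu_3^2=g\int_{\Oi}(\rint-\rext).
\]
If $g=0$, we obtain a bubble for every small $\alpha$. If $g\ne0$, the last integral must vanish, which is Archimedes' principle. Its $\alpha$-derivative at $(\alpha,g,\omega)=0$ is $W''(0)\abs{B(0,R_0)}>0$, so exactly one small $\alpha$ is selected.

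Thus the bubbles of \cite{JT} survive slow rotation, and near the sphere gravity merely fixes a constant. Its effect on the full set of solutions is much larger.

\subsection{Main result}

Two bodies are \emph{isotopic} if an ambient isotopy of $\R^3$ carries one to the other. A \emph{handlebody} is a body diffeomorphic to a ball with $k\ge0$ handles, or equivalently a regular neighborhood of a connected finite graph in $\R^3$. The handlebodies of genus $k=1$ are the tubular neighborhoods of knots. A handlebody is \emph{unknotted} if it is isotopic to a regular neighborhood of a graph lying in a plane. There is one unknotted isotopy class in each genus.

\begin{thm}\label{main}
Fix $\sigma$, $\rext$, $\pint$, $\Ot$, and any $g,\omega\in\R$. Let $\mathcal B\subset\R^3$ be a body. Then the following hold.
\begin{enumerate}
\item If $\omega=0$, then $\mathcal B$ is isotopic to a pressurized bubble if and only if it is isotopic to a ball.
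\item If $\omega\ne0$ and $g=0$, then $\mathcal B$ is isotopic to a pressurized bubble if and only if it is an unknotted handlebody.
\item If $\omega\ne0$ and $g\ne0$, then $\mathcal B$ is isotopic to a pressurized bubble if and only if it is a handlebody.
\end{enumerate}
Moreover, given an admissible $\mathcal B$ and a neighborhood of the origin, such a bubble exists in that neighborhood for $\alpha=0$ and every sufficiently large $c$.
\end{thm}

No smallness of $g$ or $\omega$ is assumed. The price is that a large value of $c$ makes the reference pressure $\pext^\ast$ negative. The second theorem shows that this is not the cause of the knotting.

\begin{thm}\label{main2}
Fix $\rext$, $\pint$, and $0<\pext^\ast<\pint(\rext)$, and let $R_0$ be given by \eqref{R0}. For every handlebody $\mathcal B$ there is $\kappa_0>0$, independent of $\sigma$, $g$, and $\omega$, with the following property. Suppose that
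\[
 0<R_0\,\omega^2\le\kappa_0\abs g,\qquad \abs g\le\kappa_0\abs\omega,\qquad B(0,\abs g/\omega^2)\subseteq\Ot .
\]
Then $\pext>0$ on $B(0,\abs g/\omega^2)$, and this ball contains a pressurized bubble isotopic to $\mathcal B$, with $\alpha=0$ and the given $\pext^\ast$.
\end{thm}

Knotting requires rotation, gravity, and compressibility at once. Theorem \ref{main} shows the need for the first two. If both fluids are incompressible and $g\ne0$, then Archimedes' principle forces equal densities, and $\Sigma$ is a round sphere by Alexandrov's theorem \cite{Al}.

The ``only if'' parts of Theorem \ref{main} follow quickly from classical results. Pressurization is used only in the ``only if'' part of the third item, and we do not know whether it can be dropped there. The substance of the theorem is the existence statement. The knotted bubbles are thin, and we make no claim that they are stable.

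As far as we know, these are the first knotted figures of equilibrium of a rigidly rotating fluid. In the classical problems knots are excluded by an equatorial reflection: see Lichtenstein \cite{Li} for self-gravitating liquids and Wente \cite{We} for the reflection method in capillarity. Rotating incompressible drops have been studied by Chandrasekhar \cite{Ch} and Brown and Scriven \cite{BS}, among many others. Gulliver \cite{Gu} proved the existence of toroidal drops. Kapouleas \cite{Ka2} obtained slowly rotating drops of complicated shape by gluing spheres, and our construction for $g=0$ is in the spirit of his. For gas bubbles, Lai and Weinstein \cite{LW} found a non-spherical equilibrium in a swirling inviscid liquid. In a different direction, Enciso and Peralta-Salas \cite{EP} realized every knot as a vortex tube of a steady Euler flow without free boundary.

Our bubbles are unions of many nearly round beads joined by catenoidal necks. Each neck transmits a tension proportional to its radius, and each bead carries a load proportional to $\nabla(W\circ\psi)$. In the limit of small beads one sees a network of inextensible strings. This picture comes from the gluing method of Kapouleas \cite{Ka1,Ka2} and from work of Butscher and Mazzeo \cite{BM} and Butscher \cite{Bu1,Bu2}. The closest result is \cite{Bu2}. There constant mean curvature surfaces in a Riemannian manifold are shown to condense onto nondegenerate networks obeying the same string equation, and the existence of nontrivial networks is left open.

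We need a version for prescribed curvature that allows continuous symmetries and holds for all small bead sizes, and we prove it in full as Theorem \ref{glue}. The proof borrows the dislocations of Breiner and Kapouleas \cite{BK}, weighted estimates of the kind used by Mazzeo and Pacard \cite{MP}, and the flux formula of Korevaar, Kusner, and Solomon \cite{KKS}. We use the flux formula exactly, rather than asymptotically, so a crude approximate solution suffices.

The main new step is to find nondegenerate networks of every isotopy type, and this is where gravity enters. When $g\ne0$, a short vertical string on the axis floats like a spar buoy: its lower half is denser than the liquid and its upper half is lighter. We show that rotation pushes such a rod away from the axis like a point mass, while its vertical response is far stiffer. We can therefore join many rods by horizontal strings at heights of our choosing. The equilibrium problem reduces to a rotating planar linkage, whose equations do not see those heights. Grid diagrams \cite{Cr} then show that the linkage and the heights can be chosen to produce any handlebody.

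\section{Beaded surfaces}\label{sec:beads}

In this section we solve the curvature equation on a collection of unit spheres joined by necks, up to finitely many obstructions on each sphere. All implicit constants are independent of the number of spheres and of the sizes of the necks. We fix a smooth $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

\subsection{Model surfaces and weighted spaces}

\begin{dfn}
A \emph{configuration} is a finite connected graph with vertices $v$ (beads) of degree at most three and edges $j$ (links), together with the following data. Each link has a size $\tau_j>0$. If $j$ joins $v$ and $v'$, it has unit vectors $n_{v,j}=-n_{v',j}$. Distinct vectors $n_{v,j}$ at the same bead make an angle of at least $\pi/3$.
\end{dfn}

For small $\tau>0$ put $d_\tau=\tau\arccosh(\tau^{-1/2})$ and
\[
 Z_\tau(r)=\chi(r/\sqrt\tau)\,\tau\arccosh(r/\tau)+\big(1-\chi(r/\sqrt\tau)\big)\big(d_\tau+1-\sqrt{1-r^2}\big),\qquad \tau\le r<1.
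\]
The model bead $S_v$ is obtained from $\Sp^2$ as follows. Near $n=n_{v,j}$, let $r$ be the distance to the axis $\R n$, and write $\tau=\tau_j$. Replace the cap $\{r\le2\sqrt\tau\}$ about $n$ by the surface
\[
 x\cdot n=1+d_\tau-Z_\tau(r),\qquad \tau\le r\le2\sqrt\tau .
\]
The boundary circle $\{r=\tau\}$ is the \emph{waist} of $j$.

Identifying corresponding waists by translations gives a smooth closed surface $S$. The position $x$ jumps by a constant across each waist. The metric, the outer normal $\nu$, the second fundamental form $A$, and the curvature $\K_0$ are therefore smooth on $S$. We write $L=\Delta+\abs A^2$, and $N_j(s)$ for the annulus $\{r\le s\}$ around the waist of $j$.

On $\sqrt\tau\le r\le2\sqrt\tau$ we have $\abs{\p_r^k(Z_\tau-d_\tau)}\ls\tau^{1-k/2}$. Hence $\abs A\ls1$ for $r\ge\sqrt\tau$, and
\begin{equation}\label{K0}
 \K_0-2\text{ is uniformly bounded and supported in }\textstyle\bigcup_jN_j(2\sqrt{\tau_j}).
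\end{equation}
On $N_j(1/8)$ write the metric as $r^2(dt^2+d\phi^2)$, with $t=0$ at the waist. Where $r\le\sqrt\tau$ we have $r=\tau\cosh t$ and $r^2\abs A^2=2\sech^2t$. Elsewhere $\abs{dt/d\log r}=1+O(r^2)$. It follows that
\begin{equation}\label{conf}
 r\asymp\tau\cosh t,\qquad r^2L=L_0+V,\qquad L_0=\p_t^2+\p_\phi^2+2\sech^2t,\qquad\abs V\ls r^2 .
\end{equation}

Let $\varrho$ equal $r$ on each $N_j(1/8)$ and $1/8$ elsewhere. After dilation by $\varrho(p)^{-1}$, a geodesic disc $\mathcal D_p$ of small fixed radius about $p\in S$ has uniformly bounded geometry. Computing Sobolev norms in the dilated metric, we set
\[
 \norm u_{k,\mu}=\sup_{p\in S}\varrho(p)^{-\mu}\norm u_{W^{k,4}(\mathcal D_p)}.
\]
A function is \emph{normalized} if on every neck the Fourier modes $e^{im\phi}$, $\abs m\le1$, of both $u$ and $\p_tu$ vanish at $t=0$.

Let $r_0\in(0,1/100)$ be a constant, to be fixed in Proposition \ref{linear}. On $S_v$, let $\chi_{v,j}$ equal $\chi(r/r_0)$ near $n_{v,j}$ and zero elsewhere, and put $w_v=(1-\sum_j\chi_{v,j})x$. The matrix $M_v=\int_{\Sp^2}w_v\otimes x$ satisfies $M_v\ge I$. Our unknown is a triple $U=(u,(\zeta_{v,j}),(\lambda_v))$ consisting of a function on $S$ and vectors in $\R^3$, with norm
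\[
 \norm U=\norm u_{2,7/4}+\max\abs{\zeta_{v,j}}+\max\abs{\lambda_v}.
\]
Given centers $p_v\in\R^3$, it determines the map
\[
 X=p_v+x+u\nu+\sum_j\chi_{v,j}\zeta_{v,j}\qquad\text{on }S_v .
\]
This map also jumps by a constant across each waist, so its curvature $\K[X]$ is defined on all of $S$. We shall solve
\begin{equation}\label{proj}
 \K[X]=\HH(X)+\lambda_v\cdot w_v\qquad\text{on each }S_v
\end{equation}
for a given function $\HH$ close to $2$.

Put $J_{v,j}\zeta=(\Delta_{\Sp^2}+2)(\chi_{v,j}\,\zeta\cdot x)$, which is supported in $\{r_0\le r\le2r_0\}$. Then $\K[X]=\K_0-Lu-\sum J_{v,j}\zeta_{v,j}+Q(U)$, where $Q$ vanishes to second order at $U=0$. So \eqref{proj} reads
\begin{equation}\label{proj2}
 \mathcal LU:=Lu+\sum_{v,j}J_{v,j}\zeta_{v,j}+\sum_v\lambda_v\cdot w_v=\K_0-\HH(X)+Q(U).
\end{equation}

\subsection{Linear theory}

We start on the cylinder $\R\times\Sp^1$. There we write
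\[
 [f]_k=\sup_t\,(\cosh t)^{-7/4}\norm f_{W^{k,4}((t-1,t+1)\times\Sp^1)},
\]
and we let $f^\perp$ denote the part of $f$ in the modes $\abs m\ge2$.

\begin{lem}\label{cat}
There is a linear map $G$, commuting with rotations in $\phi$, such that the following hold.
\begin{enumerate}
\item If $[f]_0<\infty$, then $Gf$ is normalized, $L_0Gf=f$, and $[Gf]_2\ls[f]_0$.
\item With norms taken in $L^2(\Sp^1)$,
\begin{equation}\label{green}
 \norm{Gf(t)}\ls\abs{\int_0^te^{\abs{t-s}}\norm{f(s)}ds}+\int_\R e^{-2\abs{t-s}}\Vert f^\perp(s)\Vert\,ds .
\end{equation}
\item If $u\in W^{2,4}$ is normalized and has compact support, then $GL_0u=u$.
\end{enumerate}
\end{lem}
\begin{proof}
In the modes $\abs m\le1$ we solve the ordinary differential equation with zero Cauchy data at $t=0$. Since $\sech^2$ is integrable, Gronwall's inequality bounds the resulting kernel by $Ce^{\abs{t-s}}$.

In the modes $\pm m$ with $m\ge2$, the homogeneous solutions are $e^{\pm mt}(m\mp\tanh t)$, and we use the Green function
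\[
 -\frac{e^{-m\abs{t-s}}\,(m+\tanh\max\{t,s\})(m-\tanh\min\{t,s\})}{2m(m^2-1)}.
\]
Its modulus is at most $e^{-2\abs{t-s}}$. Parseval's identity and Minkowski's inequality now give \eqref{green}. Because $1<7/4<2$, the right side of \eqref{green} is $O([f]_0\cosh^{7/4}t)$, and interior estimates give the first item. The third item holds mode by mode.
\end{proof}

\begin{prop}\label{linear}
The constant $r_0$ can be fixed so that, whenever $\max\tau_j$ is small enough, $\mathcal L$ has a linear right inverse $\mathcal R$ with $\norm{\mathcal Rf}\ls\norm f_{0,-1/4}$. The first component of $\mathcal Rf$ is normalized.
\end{prop}
\begin{proof}
Let $\norm f_{0,-1/4}=1$.

\emph{Step 1 -- The necks:} By \eqref{conf} and Lemma \ref{cat}, we can fix $r_0$ so that $\chi(r/2r_0)VG$ has norm at most $1/2$ with respect to $[\cdot]_0$. A Neumann series then gives a normalized solution of
\[
 \big(L_0+\chi(r/2r_0)V\big)u_j=\chi(r/2r_0)\,r^2f\qquad\text{with}\qquad[u_j]_2\ls\tau_j^{7/4}.
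\]
In particular, $Lu_j=f$ on $N_j(2r_0)$. The function $u'=\sum_j\chi(r/r_0)u_j$ satisfies $\norm{u'}_{2,7/4}\ls1$, and $\tilde f=f-Lu'$ vanishes on every $N_j(r_0)$.

\emph{Step 2 -- The spheres:} Extend $\tilde f|_{S_v}$ by zero to $\Sp^2$. Since $M_v\ge I$, there is a unique $\lambda_v=O(1)$ for which $\tilde f-\lambda_v\cdot w_v$ is orthogonal to the linear functions. Let $\tilde u_v$ be the solution of $(\Delta+2)\tilde u_v=\tilde f-\lambda_v\cdot w_v$ that is orthogonal to them as well. It is bounded in $W^{2,4}(\Sp^2)$. It is also bounded in $C^2$ on the caps $\{r\le r_0/2\}$, because the right side vanishes for $r<r_0$.

Choose $\zeta_{v,j}$ so that $\zeta_{v,j}\cdot x$ has the same value and gradient as $\tilde u_v$ at $n_{v,j}$. Then $u_v=\tilde u_v-\sum_j\chi_{v,j}\zeta_{v,j}\cdot x$ satisfies
\[
 (\Delta+2)u_v+\sum_jJ_{v,j}\zeta_{v,j}+\lambda_v\cdot w_v=\tilde f ,
\]
and $\abs{\nabla^ku_v}\ls r^{2-k}$ on these caps for $k\le2$.

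\emph{Step 3 -- Patching:} Multiply $u_v$ by $1-\chi(r/2\sqrt{\tau_j})$ near each $n_{v,j}$. The product is a function on $S_v$ that vanishes near the waists. Adding these functions to $u'$ gives a normalized $u$, and $U=(u,\zeta,\lambda)$ satisfies $\norm U\ls1$. The error $\mathcal LU-f$ is bounded and supported where $2\sqrt{\tau_j}\le r\le4\sqrt{\tau_j}$. Hence $\norm{\mathcal LU-f}_{0,-1/4}\ls\max\tau_j^{1/8}$, and a second Neumann series removes the error.
\end{proof}

\subsection{Nonlinear theory}

\begin{prop}\label{nonlinear}
There is a universal $\theta_0>0$ with the following property. Let a configuration, centers $p_v$, and a smooth function $\HH$ on $\bigcup_vB(p_v,2)$ be given, with
\[
 \theta:=\max_j\tau_j^{1/8}+\norm{\HH-2}_{C^1}\le\theta_0 .
\]
Then \eqref{proj} has a solution with $\norm U\ls\theta$ for which the following hold.
\begin{enumerate}
\item The map $X$ embeds each $S_v$. It sends the waist of $j$ to the boundary of a disc $D_{v,j}$ in the plane normal to $n_{v,j}$ through
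\[
 q_{v,j}=p_v+(1+d_{\tau_j})n_{v,j}+\zeta_{v,j}.
\]
The rest of $X(S_v)$ lies strictly on the same side of this plane as $p_v$.
\item The surface $X(S_v)$ and the discs $D_{v,j}$ bound a topological ball $B_v\subset B(p_v,1+O(\theta))$ of volume $4\pi/3+O(\theta)$. The segments $[p_v,q_{v,j}]$ form an unknotted star in $B_v$.
\item Let $\upsilon$ be the outer conormal of $X(S_v)$, and define the fluxes and loads
\[
 \Phi_{v,j}=\int_{\p D_{v,j}}\upsilon-n_{v,j}\int_{D_{v,j}}\HH,\qquad\Lambda_v=\int_{B_v}\nabla\HH .
\]
Then $\Phi_{v,j}=2\pi\tau_j(n_{v,j}+O(\theta))$. Moreover, with $\nu_X$ the outer normal of $X$,
\begin{equation}\label{flux}
 -\sum_j\Phi_{v,j}-\Lambda_v=\int_{X(S_v)}(\lambda_v\cdot w_v)\,\nu_X=(M_v+O(\theta))\lambda_v .
\end{equation}
\item For a fixed graph and a fixed $\HH$, the vectors $\zeta_{v,j}$, $\Phi_{v,j}$, and $\Lambda_v$ depend continuously on the centers, sizes, and directions.
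\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1 -- Existence:} After dilation by $\varrho(p)^{-1}$, the map $X$ differs on $\mathcal D_p$ from a translate of the model by $O(\varrho(p)^{3/4}\norm U)$ in $W^{2,4}$. Curvature is linear in second derivatives, with coefficients that are smooth in first derivatives, and $W^{2,4}\hookrightarrow C^1$. Undoing the dilation costs a factor $\varrho^{-1}$. So for small $U$ and $U'$,
\begin{equation}\label{quad}
 \norm{Q(U)-Q(U')}_{0,1/2}\ls(\norm U+\norm{U'})\norm{U-U'}.
\end{equation}
Also $\abs{\HH(X)-\HH(X')}\ls\theta\norm{U-U'}$, and $\norm{\K_0-\HH(X)}_{0,-1/4}\ls\theta$ by \eqref{K0}. Thus $U\mapsto\mathcal R(\K_0-\HH(X)+Q(U))$ is a contraction on a ball of radius $C\theta$. Its fixed point solves \eqref{proj2}, and $u$ is normalized.

For a fixed graph, the surfaces $S$ belonging to nearby data can be identified by a smooth family of diffeomorphisms. Each operation in the proof of Proposition \ref{linear} is then strongly continuous in the data. The Neumann series and the Picard iteration converge locally uniformly, which proves the fourth item.

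\emph{Step 2 -- Separation from the waist plane:} The bound $\abs u\ls\theta r^{7/4}$ does not keep the two sheets of a neck apart, so we improve it. Fix $j$, write $\tau=\tau_j$, and let $\tilde u=\chi(2r/r_0)u$ on $N_j(r_0)$. On the half of this neck that lies in $S_v$ we have $\abs{\HH(X)-\HH(q_{v,j})}\ls\theta r$. So \eqref{conf}, \eqref{proj2}, and \eqref{quad} give
\[
 L_0\tilde u=r^2(f_0+f_1),\qquad f_0=\chi(2r/r_0)\big(\K_0-\HH(q_{v,j})\big),\qquad\norm{f_1}_{0,1/2}\ls\theta .
\]
The function $f_0$ does not depend on $\phi$, and $\abs{f_0}\ls\mathbf 1_{\{r\le2\sqrt\tau\}}+\theta$.

Now apply \eqref{green} to $\tilde u=GL_0\tilde u$, using $r\asymp\tau e^{\abs t}$. The first integral is $O(r\min\{r,\sqrt\tau\}+\theta r^2)$. Only $f_1$ enters the second, which is $O(\theta r^2)$ because $e^{-2\abs{t-s}}r(s)^2\ls r(t)^2$ and $\int r(s)^{1/2}ds\ls1$ over the neck. Interior estimates then yield
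\[
 \abs u\ls r\min\{r,\sqrt\tau\}+\theta r^2\qquad\text{for }r\le r_0/2 .
\]

In this region the signed distance of $X$ from the waist plane is $Z_\tau-u\,\nu\cdot n_{v,j}$. For $r\le\sqrt\tau$ we have $Z_\tau=\tau\abs t$ and $\abs{\nu\cdot n_{v,j}}=\abs{\tanh t}$, so
\[
 \abs{u\,\nu\cdot n_{v,j}}\ls\tau\,\frac{\sinh 2t}{2t}\,Z_\tau\ls\frac{Z_\tau}{\abs{\log\tau}}.
\]
For $\sqrt\tau\le r\le r_0/2$ we have $Z_\tau\gtrsim\tau\abs{\log\tau}+r^2$, so $\abs u\ls(\abs{\log\tau}^{-1/2}+\theta)Z_\tau$. On the rest of $S_v$ the distance is at least $r_0^2/8-O(\theta)$. Hence it vanishes on the waist and is positive elsewhere.

\emph{Step 3 -- The balls:} Intrinsic and Euclidean distances on $S_v$ are uniformly comparable, and the displacement $X-p_v-x$ is $O(\theta)$ in $C^1$. Multiplying this displacement by $s\in[0,1]$ therefore gives an isotopy of embeddings of $S_v$. The estimates of Step 2 hold for each $s$, so the capped surfaces are embedded too.

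Throughout the isotopy, the segment from $p_v$ to the center of a waist makes an angle $O(\theta)$ with the axis of that neck. Points of the neck have distance at least $r/2$ from this axis and distance $O(r)$ from the center. So the segments never meet the surface. The model is star-shaped about its center, and the first two items follow.

\emph{Step 4 -- Fluxes:} The curve $\p D_{v,j}$ is the polar graph of $\tau_j+u$, and $\abs u/\tau_j+\abs{\nabla u}\ls\theta$ at the waist. This gives the estimate for $\Phi_{v,j}$. The identity $\Delta_XX=-\K[X]\nu_X$ and the divergence theorem give
\[
 \int_{X(S_v)}\K[X]\,\nu_X=-\sum_j\int_{\p D_{v,j}}\upsilon,\qquad
 \int_{X(S_v)}\HH\,\nu_X=\Lambda_v-\sum_jn_{v,j}\int_{D_{v,j}}\HH .
\]
Subtracting and using \eqref{proj} proves \eqref{flux}.
\end{proof}

\section{Networks of strings}

We now describe the limiting objects and show that they can be thickened to exact solutions.

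\subsection{Nondegenerate networks}

Let $h_0$ be a smooth function on an open set $\mathcal O\subseteq\R^3$.

\begin{dfn}
A \emph{network} for $h_0$ is a finite connected graph embedded in $\mathcal O$, with vertices of degree at most three, that has the following properties. We call vertices of degree one \emph{free ends} and the other vertices \emph{junctions}, and we assume that there is a junction. An edge leading to a free end is a \emph{tail}, and it is oriented toward that end.
\begin{enumerate}
\item Each edge $e$ is a $C^1$ arc $\gamma_e:[0,\ell_e]\to\mathcal O$ and carries a tension $F_e:[0,\ell_e]\to\R^3$ with
\[
 \gamma'=F/\abs F\quad\text{and}\quad F'=-\nabla h_0(\gamma).
\]
\item The tension vanishes exactly at the free ends, and $\nabla h_0\ne0$ there.
\item At each junction $v$ the edges meet at angles greater than $\pi/3$, and
\[
 \mathsf R_v:=\sum_{e\text{ leaving }v}F_e(0)-\sum_{e\text{ entering }v}F_e(\ell_e)=0 .
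\]
\end{enumerate}
\end{dfn}

Let $\mathfrak k$ be a vector space of Killing fields of $\R^3$ that annihilate $h_0$. Choose a base junction $v_0$, located at $x_0$, and let $\Pi$ be the orthogonal projection onto $\{Y(x_0):Y\in\mathfrak k\}$. Keep the graph and the lengths $\ell_e$ fixed, and write $x_v$ for the position of a junction. For $a,b\in L^\infty$ and vectors $b_v$, consider the perturbed problem
\begin{equation}\label{pert}
\begin{cases}
\gamma'=F/\abs F+a,\quad F'=-\nabla h_0(\gamma)+b&\text{on the edges}\\
F=0&\text{at the free ends}\\
\mathsf R_v=b_v&\text{at the junctions }v\ne v_0\\
(I-\Pi)(\mathsf R_{v_0}-b_{v_0})+\Pi(x_{v_0}-x_0)=0.
\end{cases}
\end{equation}
The last equation loses nothing when the perturbations vanish. Indeed, for $Y\in\mathfrak k$ the quantity $Y(\gamma)\cdot F$ is then constant on each edge and zero on the tails, so
\begin{equation}\label{noether}
 \sum_vY(x_v)\cdot\mathsf R_v=0 .
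\end{equation}

On a tail of length $\ell$ attached at $x$, the problem is equivalent to
\begin{equation}\label{tail}
 \gamma(t)=x+\int_0^t\Big(\frac{\bar F}{\vert\bar F\vert}+a\Big),\qquad
 \bar F(t)=\frac{F(t)}{\ell-t}=\frac1{\ell-t}\int_t^\ell\big(\nabla h_0(\gamma)-b\big).
\end{equation}
On the given tail $\bar F$ is bounded away from zero. So \eqref{tail} is a smooth equation for $\gamma\in C^0([0,\ell])$, and its linearization is the identity plus a compact operator.

\begin{dfn}
A tail is \emph{nondegenerate} if this linearization is injective. The tail then depends smoothly on $(x,\ell,a,b)$. If all tails are nondegenerate, then solving the initial value problem on the other edges reduces \eqref{pert} to a finite square system. Its unknowns are the junction positions and the initial tensions $F_e(0)$ of these other edges. Its equations are the junction conditions and the requirement that each such edge end at the correct junction. The network is \emph{nondegenerate} if its tails are nondegenerate and this system has invertible Jacobian.
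\end{dfn}

For a nondegenerate network, the implicit function theorem solves \eqref{pert} for all perturbations of small size $\kappa$. The solution depends continuously on the perturbation, and $\gamma$ and $F/\abs F$ change by $O(\kappa)$ uniformly.

\subsection{From networks to surfaces}

\begin{thm}\label{glue}
Let $\Gamma\subset\mathcal O$ be a nondegenerate network for $h_0$. There is $\ep_0>0$ with the following property. Suppose that $\ep,\delta\in(0,\ep_0)$, and that $h\in C^\infty(\mathcal O)$ is annihilated by $\mathfrak k$ and satisfies $\norm{h-h_0}_{C^1(\mathcal O)}<\ep_0$. Then there is a body in $\mathcal O$, isotopic to a regular neighborhood of $\Gamma$, whose boundary satisfies
\begin{equation}\label{glued}
 \K=\ep^{-1}(2+3\delta h).
\end{equation}
\end{thm}
\begin{proof}
Constants may now depend on $\Gamma$ and $h_0$. We first choose a small $\kappa>0$ and then choose $\ep_0$. We write $o(1)$ for quantities that tend to zero uniformly as $\ep_0\to0$.

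\emph{Step 1 -- Discretization:} Put $N_e=\lceil\ell_e/2\ep\rceil$. Let $\Delta_e=\ell_e/(N_e+\frac12)$ if $e$ is a tail and $\Delta_e=\ell_e/N_e$ otherwise, so that $\Delta_e=2\ep(1+o(1))$. Place beads at the parameter values $t_v=i\Delta_e$, $0\le i\le N_e$, with a single bead at each junction, and link consecutive beads. A link $j$ corresponds to a parameter interval $I_j$, with midpoint $t_j$. The midpoints cut the graph into cells $I_v$, one for each bead. If $v$ is not a junction, then $I_v$ is an interval of length $\Delta_e$, and we put $l_v=\Delta_e$. At junctions we put $l_v=1$.

Let $\mathcal C$ be the compact convex set of all families of vectors $(a_j,b_v,m_j)$ with
\[
 \abs{a_j}\le\kappa,\qquad\abs{b_v}\le\kappa^2,\qquad\abs{m_j}\le\kappa^2 .
\]
Given such a family, let $a=a_j$ on $I_j$, and let $b=b_v$ on $I_v$ when $v$ is not a junction. Extend both by zero. Using the remaining $b_v$ at the junctions, solve \eqref{pert} for $(\gamma,F)$. For a link $j$ oriented from $v$ to $v'$, define
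\[
 p_v=\gamma(t_v)/\ep,\qquad\tau_jn_{v,j}=\delta\big(F(t_j)+\abs{F(t_j)}m_j\big),\qquad\HH(y)=2+3\delta h(\ep y).
\]
For small $\kappa$ and $\ep_0$ this is a configuration with $\theta\ls\delta^{1/8}$, so Proposition \ref{nonlinear} applies.

\emph{Step 2 -- A fixed point:} Define a continuous map on $\mathcal C$ by
\begin{align*}
 a_j^\ast&=\frac1{\abs{I_j}}\Big(\ep\big[2(1+d_{\tau_j})n_{v,j}+\zeta_{v,j}-\zeta_{v',j}\big]-\int_{I_j}\frac F{\abs F}\Big),\\
 b_v^\ast&=\frac1{l_v}\Big(\int_{I_v}\nabla h_0(\gamma)-\frac{\Lambda_v}{2\pi\delta}\Big),\qquad
 m_j^\ast=\frac{2\pi\tau_jn_{v,j}-\Phi_{v,j}}{2\pi\delta\abs{F(t_j)}} .
\end{align*}
The third item of Proposition \ref{nonlinear} gives $m_j^\ast=o(1)$. The second gives
\[
 \Lambda_v/2\pi\delta=2\ep\big(\nabla h_0(\gamma(t_v))+o(1)\big),
\]
and hence $b_v^\ast=o(1)$.

The oscillation of $F/\abs F$ on $I_j$ is $O(\ep+\kappa^2)$. This is clear away from the tails. On a tail it holds because $\bar F$ in \eqref{tail} is a uniformly Lipschitz function plus $O(\kappa^2)$. Since $n_{v,j}=F(t_j)/\abs{F(t_j)}+O(\kappa^2)$, we get $\vert a_j^\ast\vert\le C\kappa^2+o(1)$. So for small $\kappa$ and $\ep_0$ the map sends $\mathcal C$ into itself, and Brouwer's theorem gives a fixed point. We work with this fixed point from now on.

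\emph{Step 3 -- The surface closes and is embedded:} Integrating the first equation of \eqref{pert} over $I_j$ and using $a_j=a_j^\ast$ shows that $q_{v,j}=q_{v',j}$. Thus $X$ has no jumps, $D_{v,j}=D_{v',j}$, and $\Phi_{v',j}=-\Phi_{v,j}$. Elliptic regularity for \eqref{proj} shows that $X$ is smooth.

By the first item of Proposition \ref{nonlinear}, the balls of two linked beads meet only in their common disc. Next consider two distinct beads that are not linked. Since $\Gamma$ is embedded and its angles exceed $\pi/3$, the corresponding points of $\Gamma$ are at least $(2+c_1)\ep$ apart, for some $c_1=c_1(\Gamma)>0$. The original parametrization of $\Gamma$ is bi-Lipschitz, and $\gamma'$ has changed by $O(\kappa)$. So distances have changed by a factor $1+O(\kappa)$, and the two centers are at least $2+c_1/2$ apart. The two balls are therefore disjoint.

It follows that $X$ is an embedding and bounds $B=\bigcup_vB_v$. By the second item of Proposition \ref{nonlinear}, $B$ is a regular neighborhood of the union of the segments $[p_v,q_{v,j}]$. After multiplication by $\ep$, this polygonal graph is within $O(\kappa)+o(1)$ of $\Gamma$ in the Lipschitz norm, apart from a slight shortening of the tails. Hence it is isotopic to $\Gamma$.

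\emph{Step 4 -- The multipliers vanish:} The equation $m_j=m_j^\ast$ says that $\Phi_{v,j}=2\pi\delta F(t_j)$. Integrate the second equation of \eqref{pert} over $I_v$, and use $b_v=b_v^\ast$ together with the conditions at the free ends and junctions. This gives $\sum_j\Phi_{v,j}+\Lambda_v=0$ for $v\ne v_0$, and so $\lambda_v=0$ by \eqref{flux}.

At $v_0$ the same computation shows that the vector $f$ in \eqref{flux} lies in the range of $\Pi$. Choose $Y\in\mathfrak k$ with $Y(x_0)=f$ and $\abs{\nabla Y}\ls\abs f$. The flow of $Y(\ep\,\cdot)$ preserves area, volume, and $\HH$. Since $\abs{\lambda_{v_0}}\ls\abs f$, it follows that
\[
 0=\int_{\p B}(\K-\HH)\,Y(\ep y)\cdot\nu_X=\int_{X(S_{v_0})}(\lambda_{v_0}\cdot w_{v_0})\,Y(\ep y)\cdot\nu_X=\abs f^2\big(1+O(\kappa+\ep)\big).
\]
So $f=0$ and $\lambda_{v_0}=0$. The body $\ep B$ satisfies \eqref{glued}.
\end{proof}

\section{Bubble construction}

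It remains to find nondegenerate networks for $h_0=W\circ\psi$. They will be perturbations of small frames of straight strings held taut by tails. Until Section \ref{sec:final} we use only that $W$ is smooth near $0$ and satisfies \eqref{Wprop}.

\subsection{Linkages}

A \emph{linkage} is a finite graph with vertices at points $y_i$ of $\R^2$ or $\R^3$, a real stress $s_e$ on each edge, and a potential $V_i$ at each vertex, such that
\begin{equation}\label{link}
 \sum_{e=ij}s_e(y_j-y_i)+\nabla V_i(y_i)=0\qquad\text{for all }i .
\end{equation}
Together with the equations fixing the squared lengths of the edges, this is a square system for $(y,s)$. Given a base vertex $y_0$ and a projection $\Pi$, we replace the $\Pi$-component of \eqref{link} at the base vertex by an equation fixing $\Pi y_0$. The linkage is \emph{nondegenerate} if the resulting Jacobian is invertible.

This Jacobian is a bordered Hessian, so it is invertible when the following two conditions hold. The terminology is that of rigidity theory \cite{Co}.
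\begin{enumerate}
\item[(a)] There is no self-stress: if $\sum_{e=ij}\dot s_e(y_j-y_i)=0$ for all $i$, then $\dot s=0$.
\item[(b)] The quadratic form
\[
 \mathcal Q(\xi)=\sum_{e=ij}s_e\abs{\xi_i-\xi_j}^2-\sum_iD^2V_i(y_i)(\xi_i,\xi_i)
\]
is nondegenerate on the flexes with $\Pi\xi_0=0$. Here a \emph{flex} is a family $\xi$ with $(\xi_i-\xi_j)\cdot(y_i-y_j)=0$ on every edge.
\end{enumerate}
When all stresses are positive we may use the tensions $F_e=s_e(y_j-y_i)$ as unknowns instead. With $\ell_e$ the length of $e$, the system becomes
\begin{equation}\label{link2}
 y_j-y_i=\ell_e\frac{F_e}{\abs{F_e}},\qquad\sum_{e\text{ leaving }i}F_e-\sum_{e\text{ entering }i}F_e+\nabla V_i(y_i)=0 .
\end{equation}
The kernels of the two linearizations correspond, so nondegeneracy is unchanged.

Our first linkages are \emph{bouquets}. A bouquet consists of $k\ge1$ oriented closed polygons in $\R^2$, each with at least three vertices, that share the vertex $y_0=e_1$. Edges may cross. We require $\det(y_i,y_j)>0$ for every edge from $i$ to $j$, and we set
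\[
 s_e=1/\det(y_i,y_j).
\]
The determinant of $y_i$ with $\sum_{e=ij}s_e(y_j-y_i)$ is the number of edges leaving $i$ minus the number entering it, which is zero. Hence this sum equals $-\beta_iy_i$ for some $\beta_i\in\R$. So a bouquet is a linkage with $V_i(y)=\frac12\beta_i\abs y^2$. We let $\Pi$ be the projection onto $\R e_2$.

\begin{lem}\label{generic}
Every bouquet can be made nondegenerate by an arbitrarily small displacement of the vertices other than $y_0$.
\end{lem}
\begin{proof}
The determinant of the Jacobian is a rational function of the positions of these vertices. It suffices to find one placement of the same graph at which it is defined and nonzero.

Lay each polygon counterclockwise along the equilateral triangle that is inscribed in the unit circle and has a corner at $e_1$. Put three of its vertices at the corners, and let the others subdivide the sides. Along a side, $s_e\abs{y_j-y_i}$ is the reciprocal of the distance from that side to the origin. So $\beta_i=0$ at the subdividing vertices, and each polygon contributes a positive amount to $\beta_i$ at its corners.

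A self-stress vanishes on both edges at each corner other than $y_0$. It then vanishes along all three sides, which proves (a).

For (b), write $\mathcal Q=\sum_{l=1}^k\mathcal Q_l$ as a sum over the polygons, and let $y^\perp=(-y_2,y_1)$. Along each side, the tangential component of a flex is constant. Since a triangle is infinitesimally rigid, on the $l$th polygon
\[
 \xi_i=t_l+\vartheta_ly_i^\perp+\xi_i',
\]
where $t_l\in\R^2$, $\vartheta_l\in\R$, and $\xi'$ is normal to the sides and vanishes at the corners. Each polygon is in equilibrium by itself, so $y^\perp$ lies in the null space of $\mathcal Q_l$. Therefore
\[
 \mathcal Q(\xi)=\sum_{e=ij}s_e\abs{\xi_i'-\xi_j'}^2-\sum_lC_l\abs{t_l}^2\qquad\text{with }C_l>0 .
\]
The first sum is positive definite in $\xi'$, which varies independently of the rigid parts. If all $t_l$ vanish, then $\xi_0=\vartheta_le_2$ for each $l$, and $\Pi\xi_0=0$ forces every $\vartheta_l$ to vanish. So $\mathcal Q$ is negative definite on the rigid parts, and (b) follows.
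\end{proof}

The second family will be used when $g=0$. From now on $r$ denotes the distance to the $x_3$-axis, and $e_r$ and $e_\phi$ are the radial and azimuthal unit vectors.

\begin{lem}\label{ladder}
Let $k\ge1$ and $t_i=-1+2i/k$ for $0\le i\le k$. Consider the ladder in $\R^3$ with vertices $(t_i,\pm(1-\mu(1-t_i^2)),0)$, two rails, and $k+1$ rungs. Let the potential be $\sqrt2\,r$ at its four corners and zero at the other vertices. Take a corner as base vertex, with $\Pi$ the projection onto the span of $e_\phi$ and $e_3$. For small $\mu>0$ the ladder is a nondegenerate linkage with positive stresses.
\end{lem}
\begin{proof}
Give every rail edge the stress $k/2$, so that the $e_1$-component of its tension is $1$. Give each inner rung a tension equal to the jump in slope of the upper rail. Give the two outer rungs a tension equal to $1$ minus the slope of the last edge of that rail. Then \eqref{link} holds, and the stresses are positive for small $\mu>0$. By continuity it suffices to prove nondegeneracy at $\mu=0$.

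A self-stress vanishes on the edges at the two left corners, and then successively on all other edges. This proves (a).

On vertical displacements $\mathcal Q$ is nonnegative and vanishes only on translations. A horizontal flex moves the upper and lower rails in the direction $e_1$ by amounts $a\pm a'$. It moves the $i$th rung in the direction $e_2$ by $b+b't_i+\tilde b_i$, where $\tilde b_0=\tilde b_k=0$. The Hessian of the potential at a corner is $e_\phi\otimes e_\phi$, so
\begin{align*}
 \mathcal Q&=k\sum_i(\tilde b_{i+1}-\tilde b_i)^2+4b'^2+4a'^2-2\big(a^2+b^2+(b'-a')^2\big)\\
 &=k\sum_i(\tilde b_{i+1}-\tilde b_i)^2+2(a'+b')^2-2a^2-2b^2 .
\end{align*}
Thus the null space of $\mathcal Q$ on flexes is spanned by the rotation $e_3\times y$ and the translation $e_3$. The condition $\Pi\xi_0=0$ defines a complement of this space, which proves (b).
\end{proof}

\subsection{Networks of prescribed type}

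Given a bouquet and distinct heights $z_e$ for its edges, we define its \emph{frame} in $\R^3$. It consists of the horizontal \emph{bars} $[y_i,y_j]\times\{z_e\}$, together with the shortest vertical segment over each $y_i$ that joins all the bars ending there. The next lemma is a variant of Cromwell's arc presentation of knots \cite{Cr}.

\begin{lem}\label{grid}
Every handlebody of genus $k\ge1$ is isotopic to a regular neighborhood of the frame of a nondegenerate bouquet in which all $\beta_i$ are positive and the vertices are distinct and in strictly convex position.
\end{lem}
\begin{proof}
The handlebody is a regular neighborhood of a wedge of $k$ circles. Stretch their common point to a short segment, which the $2k$ ends leave at different points. This does not change the regular neighborhood.

Draw a diagram of this graph using only horizontal and vertical segments, no two collinear, with the stretched segment vertical. If the horizontal strand is on top at some crossing, turn a small disc about that crossing through a right angle and make the diagram rectilinear again. In this way we arrange that vertical strands always pass over horizontal ones.

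We may therefore place the vertical segments in a vertical plane, and realize each horizontal segment as an arc behind that plane at its own height. Bend the plane onto the cylinder $\{r=1\}$, with the arcs inside and the stretched segment over $e_1$. Each arc now lies in its own horizontal disc. Up to isotopy it can be replaced by any other arc in that disc that has the same ends and avoids the other vertical segments.

Orient the $k$ loops. Replace the arc from $y_i$ to $y_j$ by two chords through a new point of the circle, chosen near the midpoint of the counterclockwise arc from $y_i$ to $y_j$. Raise one of these chords slightly, inserting a short vertical segment over the new point. The result is the frame of a bouquet with distinct vertices on the unit circle, since each chord advances by an angle in $(0,\pi)$. Moreover,
\[
 \beta_i=\sum_{e=ij}s_e(1-y_i\cdot y_j)>0 .
\]
Positivity, strict convexity, and the isotopy type all persist under the displacement provided by Lemma \ref{generic}.
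\end{proof}

We next supply the forces $\beta_iy_i$. Assume $g\ne0$, and put $H(z)=h_0(0,0,z)=W(-gz)$. For small $T_0>0$, let $z_-<0<z_+$ be the solutions of $H(z)=T_0$, so that $\abs{z_\pm}\asymp T_0^{1/2}$. Put $T=T_0-H$. The segments of the axis from the origin to $z_\pm e_3$, with tensions $\pm Te_3$, are tails whose pulls at the origin cancel. We call this pair of tails a \emph{rod}.

\begin{lem}\label{rod}
For small $T_0>0$ the following hold.
\begin{enumerate}
\item Both tails are nondegenerate. If their point of attachment moves by $y\in\R^2$, then to first order they move horizontally by $\xi(z)y$, where $\xi=1+O(T_0^{1/2})$.
\item Attach the upper tail at $(y,w+z')$ with length $z_+-z'$, and the lower tail at $(y,w+z'')$ with length $\abs{z_-}+z''$. To first order in $(y,w,z',z'')$, the sum of their initial tensions is $(\beta y,\hat\beta w)$. Here $\beta$ and $\hat\beta$ are continuous in $T_0$ and satisfy
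\[
 \beta\asymp(\omega^2/g)^2\,T_0^{3/2}\qquad\text{and}\qquad\hat\beta\asymp T_0^{1/2}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Put $\varpi=\omega^2/g$. On the axis $D^2h_0=\diag(\varpi T',\varpi T',H'')$. In the linearization of \eqref{tail}, the vertical component is constant, and each horizontal component satisfies
\[
 T(z)\,\xi'(z)=\varpi\int_z^{z_\pm}T'\xi\,dz .
\]
We have $T(z)=-\int_z^{z_\pm}T'$, and $T'$ has one sign on each tail. So $\xi'$ is $-\varpi$ times a weighted average of $\xi$. If $\abs{\varpi z_\pm}<1$, then $\xi(0)=0$ forces $\xi=0$. The solution with $\xi(0)=1$ satisfies $\xi=1+O(T_0^{1/2})$ and $\xi'=-\varpi(1+O(T_0^{1/2}))$. This proves the first item.

The initial tension of a tail is the integral of $\nabla h_0$ along it. So the $y$-derivative of the sum is horizontal, and it is multiplication by
\[
 \beta=\varpi\int_{z_-}^{z_+}T'\xi=-\varpi\int_{z_-}^{z_+}T\xi'=\varpi^2\big(1+O(T_0^{1/2})\big)\int_{z_-}^{z_+}T .
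\]
When $y=0$ the tails remain on the axis, and the sum is
\[
 \big[H(z_++w)-H(w+z')+H(w+z'')-H(z_-+w)\big]e_3 .
\]
Since $H'(0)=0$, this gives $\hat\beta=H'(z_+)-H'(z_-)$.
\end{proof}

\begin{prop}\label{knotted}
Let $g\ne0$. If $\omega\ne0$, then every handlebody is isotopic to a regular neighborhood of a nondegenerate network for $W\circ\psi$, with $\mathfrak k$ spanned by $e_3\times x$. If $\omega=0$, the same holds for the ball, with $\mathfrak k$ the horizontal translations. The network can be taken in any neighborhood of the origin.
\end{prop}
\begin{proof}
For the ball we use a single rod with its junction at the origin. The Jacobian is $\diag(\beta,\beta,\hat\beta)$ if $\omega\ne0$ and $\diag(1,1,\hat\beta)$ if $\omega=0$. Now let $\omega\neq0$, let the genus be positive, and take the bouquet and the heights from Lemma \ref{grid}.

\emph{Step 1 -- A linkage in space:} Multiply all $s_e$ and $\beta_i$ by a small factor $\mu>0$. By Lemma \ref{rod} there are rods with parameters $T_i\asymp\mu^{2/3}$ whose coefficients $\beta$ equal the new $\beta_i$. Their vertical coefficients satisfy $\hat\beta_i\asymp\mu^{1/3}$. The points $(y_i,0)\in\R^3$ form a linkage with potentials
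\[
 V_i(y,w)=\tfrac12\beta_i\abs y^2+\tfrac12\hat\beta_iw^2 .
\]
Its Jacobian splits into that of the bouquet and the matrix of the form $\sum s_e(w_i-w_j)^2-\sum\hat\beta_iw_i^2$. This form is negative definite for small $\mu$, because $s_e=O(\mu)$. So the linkage is nondegenerate.

Choose disjoint discs about the points $y_i$, each of which avoids the edges not incident to its center. We fix $\mu$ so small that, in addition, the points $\xi(z)y_i$ from Lemma \ref{rod} lie well inside these discs and the rods lie in the given neighborhood of the origin.

\emph{Step 2 -- Perturbation:} For $\eta>0$, take the graph of the frame with all lengths multiplied by $\eta$. Its junctions are the ends of the bars, and we orient its vertical edges upward. Let $z_i'$ and $z_i''$ be the largest and smallest heights of the bars at $y_i$. To the top junction over $y_i$ attach the upper tail of the $i$th rod, with its length decreased by $\eta z_i'$. To the bottom junction attach the lower tail, with its length increased by $\eta z_i''$. Every junction now has degree three. Choose a base junction over $y_0=e_1$, and replace the $e_2$-component of its balance equation by $x_{v_0}\cdot e_2=0$.

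On the edges of the frame write $\gamma(t)=\eta\hat\gamma(t/\eta)$. Write $F(t)=\eta\hat F(t/\eta)$ on the bars, and $F(t)=T_ie_3+\eta\hat F(t/\eta)$ on the vertical edges over $y_i$. Then $\hat F'=-\nabla h_0(\eta\hat\gamma)$, and $\hat\gamma'$ is the direction of $\hat F$ or of $T_ie_3+\eta\hat F$, respectively. At each junction the terms $\pm T_ie_3$ cancel. So the finite system, divided by $\eta$, extends smoothly to $\eta=0$.

At $\eta=0$ each $\hat F$ is constant, since $\nabla h_0(0)=0$. The equations for the vertical edges then say that the junctions belonging to the $i$th rod lie at $(\tilde y_i,w_i+z_e)$, for a single point $(\tilde y_i,w_i)$. All but one of the balance equations at these junctions determine the tensions $\hat F$ of the vertical edges. We replace the remaining one by the sum of all of them. By Lemma \ref{rod}, this sum is the second equation of \eqref{link2} at $(\tilde y_i,w_i)$, with the prescribed modification when $i=0$. The equation for a bar is the first equation of \eqref{link2}, because its height $z_e$ cancels.

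Thus the system at $\eta=0$ reduces to the nondegenerate linkage of Step 1. The implicit function theorem gives a solution with invertible Jacobian for small $\eta>0$. The omitted balance equation follows from \eqref{noether}, since $e_3\times x_{v_0}$ is a nonzero multiple of $e_2$.

\emph{Step 3 -- The isotopy type:} After dilation by $\eta^{-1}$, the edges other than the tails converge in $C^1$ to the frame. The tails are nearly vertical. By Lemma \ref{rod}, the dilated tails of the $i$th rod project into the disc about $y_i$. So for small $\eta$ the network is embedded, and its angles are close to $\pi/2$ or $\pi$. Tails do not affect the isotopy class of a regular neighborhood, which is therefore that of the given handlebody.
\end{proof}

\begin{prop}\label{planar}
Let $g=0$ and $\omega\ne0$, and let $\mathfrak k$ be spanned by $e_3\times x$ and $e_3$. For every $k\ge1$, every neighborhood of the origin contains a nondegenerate network for $W\circ\psi$ whose regular neighborhood is the unknotted handlebody of genus $k$.
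\end{prop}
\begin{proof}
Here $h_0$ is a function of $r$ with $h_0(0)=0$ and $h_0'(r)>0$ for $r>0$. A radial segment from $r=r_1>0$ to $r=r_1+\ell$ is a tail, with initial tension $(h_0(r_1+\ell)-h_0(r_1))e_r$.

This tail is nondegenerate. Indeed, the radial and vertical components of a linearized solution are constant. The azimuthal component satisfies
\[
 \xi'(r)\int_r^{r_1+\ell}h_0'(s)\,ds=\int_r^{r_1+\ell}h_0'(s)\,\frac{\xi(s)}s\,ds .
\]
If $\xi(r_1)=0$, this gives $\sup\abs{\xi/r}\le\frac\ell{r_1+\ell}\sup\abs{\xi/r}$, and so $\xi=0$.

Fix a small $\ell$. Take the ladder of Lemma \ref{ladder}, multiply its stresses and potentials by $h_0(\ell)/\sqrt2$ and its lengths by $\eta$, and attach radial tails of length $\ell$ at its corners. Write $x_v=\eta\hat x_v$, and do not rescale the tensions. After the endpoint equations are divided by $\eta$, the finite system extends smoothly to $\eta=0$, where it is \eqref{link2} for the ladder. The implicit function theorem and \eqref{noether} give a nondegenerate network for small $\eta>0$. Its angles are close to $\pi/2$, $3\pi/4$, or $\pi$, and it is isotopic to the planar ladder with four tails.
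\end{proof}

\subsection{Proof of main result}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1 -- Necessity:} A compact, connected, orientable three-manifold with nonnegative Ricci curvature and nonempty, strictly mean convex boundary is a handlebody. This is due to Meeks, Simon, and Yau \cite[Theorem 5]{MSY}; see also \cite[Theorem 2.11]{FL}. A pressurized bubble has $\K_\Sigma>0$, so it is a handlebody.

Suppose next that $\psi$ is invariant under translation in a direction $e$. Then \eqref{pmc} is invariant under reflection in every plane normal to $e$, and Alexandrov's method of moving planes applies \cite{Al,We}. It shows that $\Oi$ is symmetric about one such plane, and that every line parallel to $e$ that meets $\Oi$ does so in an interval.

If $g=0$, we take $e=e_3$. By symmetry $\Sigma$ meets the plane orthogonally, so the bubble is a vertical thickening of a smooth, connected planar domain. It is therefore an unknotted handlebody.

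If $\omega=0$, we may take any horizontal $e$. All the planes of symmetry contain the centroid, so the bubble is a solid of revolution whose horizontal sections are discs. It is therefore isotopic to a ball.

\emph{Step 2 -- Balls without gravity:} Let $g=0$ and $\alpha=0$, and put
\[
 \Theta(r)=\frac1{\sigma r}\int_0^rt\,\big(c+W(\omega^2t^2/2)\big)\,dt .
\]
For large $c$ we have $\Theta'>0$, and $\Theta(r_1)=1$ for some $r_1\le2\sigma/c$. The two graphs $x_3=\pm\int_r^{r_1}\Theta(1-\Theta^2)^{-1/2}$ form a smooth convex surface with $\K=(r\Theta)'/r$. This surface solves \eqref{pmc} and shrinks to the origin as $c\to\infty$.

\emph{Step 3 -- All other cases:} Proposition \ref{knotted} or Proposition \ref{planar} provides a nondegenerate network of the required type. We take it in a neighborhood $\mathcal O\subseteq\Ot$ of the origin so small that $\psi(\mathcal O)$ lies in the range of $\hint$. For large $c$, apply Theorem \ref{glue} with
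\[
 h=h_0=W\circ\psi,\qquad\ep=\frac{2\sigma}c,\qquad\delta=\frac2{3c}.
\]
Then \eqref{glued} is \eqref{pmc} with $\alpha=0$. With $\rint=\hint^{-1}\circ\psi$ and $\pext^\ast=\pint(\rext)-c$, the resulting body is a bubble. It is pressurized because $c>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Take $\alpha=0$, so that $c=\pint(\rext)-\pext^\ast>0$. Put $\mathsf L=\abs g/\omega^2$ and $s_0=g^2/\omega^2\le\kappa_0^2$. Then
\[
 \psi(\mathsf Lx)=s_0\psi_0(x),\qquad\text{where }\psi_0=\tfrac12r^2-(\operatorname{sgn}g)\,x_3 .
\]
As $s_0\to0$, the rotation-invariant functions $h=s_0^{-2}W(s_0\psi_0)$ converge to $h_0=\frac12W''(0)\psi_0^2$ in $C^1(B(0,1))$. For each sign of $g$, apply Proposition \ref{knotted} to $\psi_0$ and the function $s\mapsto\frac12W''(0)s^2$. This gives a nondegenerate network for $h_0$ in $B(0,1)$ whose regular neighborhood is isotopic to $\mathcal B$. It does not depend on $\sigma$, $\abs g$, or $\omega$.

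If $\kappa_0$ is small, then Theorem \ref{glue} applies with
\[
 \ep=\frac{R_0}{\mathsf L}\le\kappa_0\qquad\text{and}\qquad\delta=\frac{2s_0^2}{3c}.
\]
Dilating the resulting body by $\mathsf L$ gives a body in $B(0,\mathsf L)$ with $\sigma\K=c+W(\psi)$, which is the required bubble. Finally, $\abs{\pext-\pext^\ast}\le\frac32\rext\kappa_0^2$ on $B(0,\mathsf L)$, so $\pext>0$ there when $\kappa_0$ is small.
\end{proof}

\end{document}
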